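\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{Rtheorem}{Robust cycles}
\newtheorem*{Ltheorem}{Absence of a local mechanism}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[teor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ws}{W^{\mathrm s}}
\newcommand{\Wu}{W^{\mathrm u}}
\newcommand{\Wss}{W^{\mathrm{ss}}}
\newcommand{\Wuu}{W^{\mathrm{uu}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Orb}{Orb}

\title[Robust cycles in higher coindex]{Heterodimensional cycles of higher coindex:\\ robust cycles by $C^r$ perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

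\begin{abstract}
We study heterodimensional cycles of arbitrary coindex, in any dimension, under $C^r$ perturbations, $2\leqslant r\leqslant\infty$. Such a cycle is $C^r$ approximated by $C^1$ robust heterodimensional cycles whenever the limit set is hyperbolic. The same holds, with no assumption on the global dynamics, when the multipliers of the two saddles satisfy a dissipativity inequality. In general, the possible exceptions are $C^1$ nowhere dense among the cycles of a given pair of saddles. Unlike in coindex one, the phenomenon is not local: we exhibit a cycle of coindex two near which no smooth perturbation creates a robust cycle. The proofs combine a renormalisation along the whole heteroclinic manifold, an analysis of its folds, and a $C^\infty$ connecting lemma based on polynomial interpolation.
\end{abstract}

\maketitle

\section{Introduction}

Palis \cite{Pal} proposed homoclinic tangencies and heterodimensional cycles as the two basic obstructions to hyperbolicity. Two saddles form a \emph{heterodimensional cycle} if their \emph{indices} (unstable dimensions) differ and the unstable manifold of each meets the stable manifold of the other. The difference of the indices is the \emph{coindex}. A generic perturbation breaks such a cycle, whereas cycles between nontrivial hyperbolic sets may be robust. Bonatti \cite{Bon} reformulated Palis' programme in terms of robust objects. Passing from one formulation to the other raises the following question.

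\begin{quote}
\emph{Is a diffeomorphism with a heterodimensional cycle a $C^r$ limit of diffeomorphisms with robust heterodimensional cycles?}
\end{quote}

The analogous statement for tangencies and $r\geqslant2$ is Newhouse's theorem \cite{New79}, see \cite{PV} for higher dimensions. In coindex one the answer is also positive. Bonatti and D\'iaz \cite{BD} proved this for $r=1$. D\'iaz and P\'erez \cite{DP} treated $r\geqslant 2$ for a class of three-dimensional cycles between saddle-foci with a heterodimensional tangency. Li and Turaev \cite{LT} then settled all cycles of coindex one in every regularity.

Higher coindex is described as widely open in \cite{BDP}. The closest work that we know is by Barrientos, D\'iaz, Ki, Lizana, and P\'erez \cite{BDKLP}. They use $C^1$ perturbations to obtain robust cycles of coindices one and two from \emph{non-escaping} cycles. These are partially hyperbolic cycles of coindex two whose heteroclinic orbits meet the strong invariant manifolds of both saddles. They point out that recurrence may be lost without this assumption, and they leave higher regularity as a further step.

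We consider all coindices and all $r\geqslant2$. We assume neither domination nor that the heteroclinic orbits meet a strong manifold. Our results are summarised as follows, see Section~\ref{ss.statements} for the precise statements.

\begin{Rtheorem}
A heterodimensional cycle of any coindex is $C^r$ approximated by robust cycles if the limit set is hyperbolic, or if its saddles satisfy a dissipativity inequality. With no assumption at all, the same holds for a $C^1$ open and dense set of cycles.
\end{Rtheorem}

\begin{Ltheorem}
There is a cycle of coindex two with a neighbourhood in which no $C^\infty$ small perturbation creates a robust heterodimensional cycle.
\end{Ltheorem}

We do not answer the question for every cycle. What is missing is a $C^r$ connecting lemma in one specific situation, see Remark~\ref{r.left}. The robust cycles we find have coindex one, and we do not claim that they contain the original saddles.

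\subsection{Our approach: renormalisation along the heteroclinic manifold}
Let $P$ and $Q$ be the saddles, with indices $p<q$, and put $k=q-p$. An orbit that follows the cycle spends $n$ iterates near $P$ and $m$ iterates near $Q$. For $k=1$, many pairs $(n,m)$ are compatible with one value of the splitting parameter, and the corresponding returns overlap. For $k\geqslant2$, the weakest directions of $P$ and $Q$ are in general independent. The parameter then freezes one of the two times, and the overlap disappears.

To recover it we use the whole $k$-dimensional manifold $N=\Wu(Q)\pitchfork\Ws(P)$. The rescaled returns converge to relations between points $z,z'\in N$ of the form
\[
y(z')=\nu+LA^jx(z),\qquad j\in\Z .
\]
Here $x$ is the weakest stable linearising coordinate of $P$, $y$ consists of $k$ unstable linearising coordinates of $Q$, $A$ is the stable linear part at $P$, and $\nu,L$ are parameters. A zero of $x$ leads to a cycle of coindex one. Otherwise we try to minimise $|x|$ along a suitable curve or surface in $N$. Since $N$ has no boundary, we either find a fold that leads to a cycle of coindex one, or go to infinity with $x$ bounded. In the latter case $N$ approaches a strong invariant manifold exponentially fast, and it remains to connect the two.

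\subsection{Robust cycles in higher coindex: precise statements}\label{ss.statements}
Let $M$ be a closed manifold of dimension $d$ and fix $2\leqslant r\leqslant\infty$. Two transitive hyperbolic sets of different indices form a heterodimensional cycle if the unstable set of each meets the stable set of the other. The cycle is \emph{$C^1$ robust} if the same holds for their continuations for all $C^1$ close diffeomorphisms. We say that $f\in\mathrm{Diff}^r(M)$ \emph{yields robust cycles} if it is a $C^r$ limit of diffeomorphisms with $C^1$ robust heterodimensional cycles.

Let $f$ have a cycle associated to saddles $P,Q$ of indices $p<q$, and let $\mathcal K$ be their chain recurrence class. The \emph{leading} multipliers of $P$ are its stable multipliers of largest modulus. Those of $Q$ are its unstable multipliers of smallest modulus. They are \emph{simple} if, counting multiplicity, they consist of one real number or one nonreal conjugate pair. The other stable multipliers of $P$ define the strong stable manifold $\Wss(P)$, and $\Wuu(Q)$ is defined in the same way. We call $P$
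\begin{itemize}
\item \emph{dissipative} if $|\lambda\sigma|<1$ for each stable multiplier $\lambda$ and each unstable multiplier $\sigma$ of $P$;
\item \emph{thin} if its leading multipliers are simple and $\{P\}$ is a connected component of $\mathcal K\cap\Wss_\loc(P)$.
\end{itemize}
For $Q$, both words refer to the same conditions for $f^{-1}$. The \emph{limit set} of $f$ is the closure of the union of all $\alpha$- and $\omega$-limit sets.

\begin{teor}\label{t.main}
Let $f\in\mathrm{Diff}^r(M)$ have a heterodimensional cycle associated to saddles $P$ and $Q$. Then $f$ yields robust cycles in each of the following cases:
\begin{itemize}
\item[(a)] the limit set of $f$ is hyperbolic;
\item[(b)] each of the two saddles is dissipative or thin;
\item[(c)] the coindex is two and the leading multipliers of one saddle are simple and nonreal.
\end{itemize}
\end{teor}

In (a) and (b) the coindex is arbitrary. Case (a) is the classical setting of first bifurcations and $\Omega$-explosions, and it requires no genericity.

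\begin{teor}\label{t.generic}
Let $\mathcal V$ be a $C^1$ open set on which the continuations of two saddles of different indices are defined. Let $\mathcal C^r$ be the set of $C^r$ diffeomorphisms in $\mathcal V$ for which these saddles form a cycle. There is a subset of $\mathcal C^r$, open and dense in $\mathcal C^r$ for the $C^1$ topology, all of whose elements yield robust cycles by $C^r$ perturbations.
\end{teor}

A \emph{contour} of a cycle is the union of the two periodic orbits and one heteroclinic orbit in each direction. The constructions of \cite{BD,LT} take place near a contour. The next result shows that this is impossible in higher coindex.

\begin{teor}\label{t.local}
Every closed $4$-manifold carries a $C^\infty$ diffeomorphism $f$ with a cycle of coindex two between dissipative saddles and the following property. There are $r_0<\infty$, a $C^{r_0}$ neighbourhood $\mathcal U$ of $f$, and an open neighbourhood $U$ of a contour such that no Kupka--Smale diffeomorphism in $\mathcal U$ has a heterodimensional cycle whose hyperbolic sets and connecting orbits lie in $U$.
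\end{teor}

\subsection{Steps of the proofs}
We use the following result.

\begin{teor}[{\cite[Theorem A]{LT}}]\label{t.LT}
A $C^r$ diffeomorphism with a heterodimensional cycle of coindex one between two saddles yields robust cycles.
\end{teor}

Call $f$ \emph{reducible} if it is a $C^r$ limit of diffeomorphisms with a cycle of coindex one between saddles. Reducible diffeomorphisms form a closed set and yield robust cycles. We may therefore assume $k\geqslant 2$ and prove reducibility. After putting the cycle in general position, there are three steps.

\smallskip
\noindent (i) \emph{If $\Wu(Q)$ meets $\Wss(P)$, or $\Wuu(Q)$ meets $\Ws(P)$, then $f$ is reducible} (Corollary~\ref{c.flip}). This step is local. It is close to an observation made in \cite{BDKLP} for cycles that involve both strong manifolds.

\smallskip
\noindent (ii) \emph{If $f$ is not reducible, then $N$ contains an unbounded connected set on which the leading coordinates of both saddles are bounded} (Proposition~\ref{p.escape}). This is the main step, and it uses none of the hypotheses (a)--(c).

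\smallskip
\noindent (iii) \emph{Under (a) or (b), such a set either cannot exist or can be perturbed into an intersection as in (i).} In the dissipative case the heteroclinic orbits may return many times to the support of the perturbation. We make the perturbation vanish at these returns with an interpolation polynomial, a device used for periodic orbits by Kaloshin and Hunt \cite{KH}.

\subsection*{Organisation of the paper}
Sections~\ref{s.setting} and~\ref{s.ren} contain the setting and the renormalisation. Steps (i) and (ii) are carried out in Sections~\ref{s.flip} and~\ref{s.folds}. Theorem~\ref{t.main} is proved in Sections~\ref{s.diss} and~\ref{s.limit}, Theorem~\ref{t.generic} in Section~\ref{s.generic}, and Theorem~\ref{t.local} in Section~\ref{s.local}.

\section{The bifurcation setting}\label{s.setting}

Let $f$ have a cycle of coindex $k=q-p\geqslant2$ and fix $X\in\Wu(P)\cap\Ws(Q)$. A \emph{perturbation} always means one that can be taken arbitrarily small. Replacing $f$ by $f^{-1}$ exchanges the roles of $P$ and $Q$.

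We write the proofs for fixed points. For periodic points, choose $P$ and $Q$ in their orbits so that the heteroclinic point under consideration lies in $\Wu(Q)\cap\Ws(P)$. Then use the linear parts of the period maps and count sojourn times in periods. The coordinates at $X$ absorb a bounded number of extra iterates. The periods matter only in Lemmas~\ref{l.foci} and~\ref{l.connecting}, where we indicate the changes.

\subsection{Normalised cycles}
We say that $f$ is \emph{normalised} if both $f$ and $f^{-1}$ satisfy conditions \textbf{(A)}--\textbf{(C)} below.

\medskip
\noindent\textbf{(A)} \emph{Linear local dynamics.} The map $f$ is $C^\infty$. At each saddle the multipliers are simple, and two of them have the same modulus only if they are conjugate. In $C^\infty$ charts at $P$ and $Q$ we have, respectively,
\[
f(\xi,u)=(A\xi,A'u),\quad(\xi,u)\in\R^{d-p}\times\R^p,\qquad
f(\eta,s)=(B\eta,B's),\quad(\eta,s)\in\R^{q}\times\R^{d-q}.
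\]
Here $A,B'$ contract and $A',B$ expand. These matrices are block diagonal, with blocks of size one or conformal blocks of size two. The coordinates of $\eta$ are ordered by nonincreasing modulus of the multiplier.

\medskip
Iterating by $f$ and undoing the iteration by the linear map, we transport $(\xi,u)$ to a neighbourhood of any point of $\Ws(P)$ or $\Wu(P)$. We do the same with $(\eta,s)$. In particular, $\xi$ is a global coordinate on $\Ws(P)$, $\eta$ is a global coordinate on $\Wu(Q)$, and both charts are available near each heteroclinic point.

Let $\lambda=\|A\|$, let $E_P$ be the leading eigenspace of $A$, and let $x$ be the component of $\xi$ in $E_P$. Let $w$ be the leading component of $\eta$. Thus
\[
\Wss(P)=\{x=0\}\subset\Ws(P),\qquad \Wuu(Q)=\{w=0\}\subset\Wu(Q).
\]
Write $\eta=(v,\bar y)\in\R^p\times\R^k$, and let $D=(D_v,D_y)$ be the diagonal matrix of the moduli of the multipliers of $B$. Put $\beta=\|D_y\|$ and let $E\subset\R^k$ be the eigenspace of $D_y$ for $\beta$. The spaces $E_P$ and $E$ have dimension one or two.

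\medskip
\noindent\textbf{(B)} \emph{The transition at $X$.} The functions $(\xi,v)$ are coordinates near $X$. Hence $\bar y=G(\xi,v)$ there, with $G(0,0)=0$. The linear map $S\colon E_P\to E$ obtained from $\partial_\xi G(0,0)$ by restriction and orthogonal projection has maximal rank.

\medskip
\noindent\textbf{(C)} \emph{Arithmetic condition.} Let $\theta=\log\beta/\log\lambda^{-1}$. Let $2\pi\varphi$ be the argument of a leading multiplier of $P$, and let $2\pi\varphi_i$ be the arguments of the nonreal multipliers of $B$, one for each pair. The numbers $1,\theta,\theta\varphi,\varphi_1,\varphi_2,\dots$ are rationally independent. We omit $\theta\varphi$ if $\dim E_P=1$.

\medskip
The limit $\Theta=\lim_{m\to\infty} D_y^m\,\partial_vG(0,0)\,D_v^{-m}$ exists. It vanishes unless the last coordinate of $v$ and the first coordinate of $\bar y$ form a conjugate pair. In that case $\dim E=1$ and $\im\Theta\subset E$. Define
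\[
y=\bar y-\Theta v\in\R^k .
\]

Let $N$ be the set of transverse intersection points of $\Ws(P)$ and $\Wu(Q)$. We regard it as a $k$-dimensional submanifold of $\Ws(P)\times\Wu(Q)$. If all intersections are transverse, it is a closed submanifold. In that case a subset of $N$ is relatively compact exactly when $\xi$ and $\eta$ are bounded on it. A point of $N$ is \emph{regular} if $y|_N$ is a local diffeomorphism there, that is, if $(u,y,s)$ are local coordinates on $M$.

\begin{lemma}\label{l.normal}
The diffeomorphism $f$ is a $C^r$ limit of normalised diffeomorphisms for which $\Wu(Q)$ and $\Ws(P)$ are everywhere transverse and $N$ has a regular point. Their orbits from $P$ to $Q$ can be taken to converge to the orbit of $X$.
\end{lemma}

\begin{proof}
Since $q+(d-p)>d$, we can make one intersection of $\Wu(Q)$ and $\Ws(P)$ transverse. After any further perturbation, a small translation supported near $X$ restores the connection from $P$ to $Q$ without changing the multipliers. We may thus assume that $f$ is $C^\infty$ and that its multipliers are nonresonant and as required in \textbf{(A)} and \textbf{(C)}. Sternberg's theorem \cite{Ste} gives the charts.

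Condition \textbf{(B)} and the regularity of one point of $N$ are open and dense conditions on the derivatives of the transitions. We obtain them by local perturbations that fix the corresponding orbits. Finally, a small closed neighbourhood of $\{P,Q\}\cup\Orb(X)$ contains no orbit going from $Q$ to $P$. So the Kupka--Smale argument, with perturbations supported outside this neighbourhood, makes $\Wu(Q)$ and $\Ws(P)$ transverse.
\end{proof}

\subsection{Local modifications}\label{ss.modif}
Let $f$ be normalised. Let $Z\subset N$ be compact, and let $b\in Z$ satisfy $b\notin f^i(Z)$ for all $i\ne0$. Choose a neighbourhood $V$ of $b$ in $M$ whose closure misses the compact set
\[
\{P,Q\}\cup\Orb(X)\cup\bigcup_{i\neq0}f^i(Z).
\]
Replace $f$ by $h\circ f$, where $h$ is supported in $V$. The new map is normalised, with smaller charts and the same $A,B,G$. If $h$ preserves $u$, the new heteroclinic manifold contains a copy of a neighbourhood of $Z$, on which $\eta$ is unchanged and $\xi$ becomes $\xi\circ h$. If $h$ preserves $s$, we change $\eta$ and keep $\xi$.

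Both $\xi$ and $\eta$ are immersions of $N$. Hence \emph{every $C^\infty$ small change of the functions $x$ and $y$, supported near $b$, is realised near $Z$ by a perturbation of $f$.} We call this a \emph{local modification}. It can be made to depend smoothly on parameters. In the same way, any point of $\Wu(Q)\cap\Ws(P)$ can be made a regular point of $N$ without changing its coordinates $\xi$ and $\eta$.

\section{The renormalisation scheme}\label{s.ren}

Let $f$ be normalised. For small $\mu\in\R^k$ put $f_\mu=h_\mu\circ f$. Here $h_\mu$ is a smooth family supported in a small ball around $X$, with $h_0=\mathrm{id}$, and near $X$ it is the translation $(v,\bar y,s)\mapsto(v,\bar y+\mu,s)$. The ball misses the rest of the orbit of $X$ and the orbits of the compact parts of $N$ that we use. Let
\[
\mathcal L=\{\,c\,\rho\, S\rho' : c>0,\ \rho\in SO(E),\ \rho'\in SO(E_P)\,\}.
\]
We regard its elements as linear maps from $E_P$ to $\R^k$.

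\subsection{Convergence of the scheme}

\begin{lemma}\label{l.passage}
For each $L\in\mathcal L$ there are times $n_l,m_l\to\infty$ and linear maps $\mu_l\colon\R^k\to\R^k$, with $\mu_l\to0$, that have the following property. Let $b,b'\in N$ and $j\in\Z$. Consider the orbit segments of $f_{\mu_l(\nu)}$ that go from a point $z$ near $b$, past $P$, to a neighbourhood of $X$ in $n_l+j$ iterates, and then past $Q$ to a point $z'$ near $b'$ in $m_l$ iterates. For large $l$, they are given by equations
\begin{equation}\label{e.passage}
u(z)=o(1),\qquad s(z')=o(1),\qquad y(z')=\nu+LA^jx(z)+o(1).
\end{equation}
The terms $o(1)$ are functions of $(\xi(z),\eta(z'),\nu)$ that tend to zero with all derivatives on compact sets. Near $b'$, the manifold $\Wu(P)$ contains a set given by $s=o(1)$, $y=\nu+o(1)$.
\end{lemma}

\begin{proof}
Write $L=c\rho S\rho'$ and extend $\rho$ by the identity on the other coordinates of $\eta$. Write $B=DJ$ and $A|_{E_P}=\lambda J'$, where $J,J'$ are orthogonal and $J$ commutes with $D$. We claim that there are even $n=n_l$ and $m=m_l$ tending to infinity with
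\[
\beta^m\lambda^n\to c,\qquad J^m\to\rho,\qquad (J')^n\to\rho'.
\]
The first condition prescribes the limit of $n-\theta m$. It is met by prescribing the limit of $\theta m/2$ modulo one and then choosing $n$. The other two conditions then prescribe the limits of $\theta\varphi m$ and $\varphi_im$ modulo one. So the claim follows from \textbf{(C)} and Kronecker's theorem. Put $\mu_l(\nu)=D_y^{-m}\rho^{-1}\nu$.

Let $X'$ be the point of the segment near $X$, before $h_\mu$ is applied. Put $(v_m,\bar y_m)=J^{-m}\eta(z')$. Then $\xi(X')=A^{n+j}\xi(z)$ and $v(X')=D_v^{-m}v_m$, and by \textbf{(B)} these values determine $X'$. The remaining conditions for an orbit segment are
\[
u(z)=(A')^{-n-j}u(X'),\qquad s(z')=(B')^ms(X'),
\]
\[
\bar y_m=\rho^{-1}\nu+D_y^m\,G\big(A^{n+j}\xi(z),D_v^{-m}v_m\big).
\]
The norms of $A^{n+j}$ and $D_v^{-m}$ are $O(\beta^{-m})$, while $\|D_y^m\|=\beta^m$. Hence the nonlinear part of $G$ contributes $O(\beta^{-m})$, with all derivatives. The last equation therefore converges to
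\[
\rho^{-1}\bar y(z')=\rho^{-1}\nu+cS\rho'A^jx(z)+\Theta v(z').
\]
Since $\Theta=0$ or $\rho=\mathrm{id}$, this gives \eqref{e.passage}. For $\Wu(P)$, use the same equations with $\xi(X')=0$.
\end{proof}

\subsection{Limit maps and their saddles}
A \emph{sheet} is a small neighbourhood in $N$ of a regular point. We identify it with its image under $y$. Different sheets may have overlapping images. Given $L$ and $\nu$, the \emph{limit maps} on the sheet of $b$ are
\[
\phi_{b,j}\big(y(z)\big)=\nu+LA^jx(z),\qquad j\in\Z .
\]
A \emph{word} is a finite composition of limit maps, possibly empty, in which each output is read in a specified sheet whose image contains it. We fix $L$ and let the words depend on a parameter $\varepsilon$ near $\varepsilon_0$. This parameter consists of $\nu$ and, possibly, finitely many parameters of local modifications. Denote by $f_{l,\varepsilon}$ the corresponding diffeomorphism $f_{\mu_l(\nu)}$.

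\begin{prop}\label{p.realise}
Let $R_\varepsilon$ be a hyperbolic fixed point, with $i$ expanding eigenvalues, of a nonempty word from a sheet to itself.
\begin{enumerate}
\item For large $l$ and $\varepsilon$ near $\varepsilon_0$, the map $f_{l,\varepsilon}$ has a saddle $R_{l,\varepsilon}$ of index $p+i$ whose unstable manifold meets $\Ws(P)$. As $l\to\infty$, exactly $p$ of its multipliers tend to infinity. The others tend to the $k$ eigenvalues at $R_\varepsilon$ and to zero.
\item Let $R'_\varepsilon$ be another such fixed point. Let $\Delta_\varepsilon$ be either $\Wu_\loc(R_\varepsilon)$ or the point $\nu$ in some sheet. Let $\Psi_\varepsilon$ be a word from the sheet of $\Delta_\varepsilon$ to that of $R'_\varepsilon$. Suppose that
\[
\Psi_\varepsilon(\zeta)\in\Ws_\loc(R'_\varepsilon),\qquad\zeta\in\Delta_\varepsilon,
\]
has a solution with $\varepsilon=\varepsilon_0$ that is transverse in the variables $(\varepsilon,\zeta)$. Then there are $\varepsilon_l\to\varepsilon_0$ such that $\Ws(R'_{l,\varepsilon_l})$ meets $\Wu(R_{l,\varepsilon_l})$ in the first case, and $\Wu(P)$ in the second. If the solution is transverse in $\zeta$ alone, the intersection exists for all large $l$ and all $\varepsilon$ in a fixed neighbourhood of $\varepsilon_0$.
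\end{enumerate}
\end{prop}

\begin{proof}
Use the coordinates $(u,\zeta)$, with $\zeta=(y,s)$, near each sheet. By the implicit function theorem, \eqref{e.passage} can be solved for $(u,\zeta')$ in terms of $(u',\zeta)$. The solution has the cross form
\[
u=o(1),\qquad \zeta'=\widehat\phi(\zeta)+o(1),\qquad
\widehat\phi(y,s)=\big(\nu+LA^jx(0,y,s),\,0\big).
\]
It is defined for $u'$ in a fixed ball, and the errors tend to zero with all derivatives, including those in $\varepsilon$. Eliminating the intermediate points gives the same form for any word $\Phi$. The resulting map $\widehat\Phi$ takes values in $\{s=0\}$ and restricts to $\Phi$ there.

Split $\zeta=(\zeta^{\mathrm u},\zeta^{\mathrm s})$ along the expanding and contracting spaces of $D\widehat\Phi$ at $(R_\varepsilon,0)$. Near this point, solve for $(u,\zeta^{\mathrm u},\zeta'^{\,\mathrm s})$ in terms of $(u',\zeta'^{\,\mathrm u},\zeta^{\mathrm s})$. In adapted norms this is a contraction, uniformly for large $l$ and in the limit. The fixed point and its local invariant manifolds are obtained from the induced contractions on spaces of bounded sequences, as in the Hadamard--Perron theorem. They therefore converge in $C^1$, jointly with $\varepsilon$. The limits of the local unstable and stable manifolds are
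\[
\{u\text{ in a ball}\}\times\Wu_\loc(R_\varepsilon)\times\{s=0\}
\qquad\text{and}\qquad
\{u=0\}\times\Ws_\loc\big((R_\varepsilon,0),\widehat\Phi\big).
\]
The first crosses $\{u=0\}\subset\Ws(P)$ transversely. Linearising the cross form gives the assertion on multipliers. This proves (1).

For (2), write the equations for an orbit that starts in the local unstable manifold, follows $\Psi_\varepsilon$, and ends in the local stable manifold. When $\Delta_\varepsilon=\{\nu\}$, start instead in the disc of $\Wu(P)$ given by Lemma~\ref{l.passage}. In the limit, these equations say that the $u$-coordinates vanish and that $\Psi_\varepsilon(\zeta)\in\Ws_\loc(R'_\varepsilon)$. A transverse solution persists under $C^1$ small changes of the equations.
\end{proof}

\section{Flips and saddle-foci}\label{s.flip}

In this section $f$ is normalised. At a regular point $b$, denote by $H_b$ the derivative of $x$ with respect to $y$ along $N$.

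\begin{lemma}\label{l.flip}
If $Lx(b)=0$ for some $b\in\Wu(Q)\cap\Ws(P)$ and $L\in\mathcal L$, then $f$ is reducible.
\end{lemma}

\begin{proof}
We may assume that $b$ is regular. We first arrange that $K=LH_b$ is hyperbolic with exactly one expanding eigenvalue.

If $S$ has rank one, modify $H_b$ so that $\operatorname{tr}K\neq0$, and multiply $L$ by a large constant. If $S$ has rank two, then $x(b)=0$ and we may use any $L\in\mathcal L$. Modify $H_b$ so that $SH_b|_E$ is invertible and not conformal. Choose $\rho$ so that $\rho SH_b|_E$ is symmetric. Its eigenvalues then have different moduli, and $L=c\rho S$ works for a suitable $c$.

For $\nu=y(b)$, the point $y(b)$ is fixed by $\phi_{b,0}$, with derivative $K$. Let $R(\nu)$ be its continuation. The derivative of $\nu\mapsto\nu-R(\nu)$ is
\[
I-(I-K)^{-1}=-K(I-K)^{-1},
\]
which maps the unstable line of $K$ onto itself. So the point $\nu$ crosses $\Ws_\loc(R(\nu))$ transversely. Proposition~\ref{p.realise}, with the empty word, gives a cycle between $P$ and a saddle of index $p+1$.
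\end{proof}

Applying the lemma to $f$ and to $f^{-1}$ gives the following.

\begin{coro}\label{c.flip}
If $\Wu(Q)$ meets $\Wss(P)$, or $\Wuu(Q)$ meets $\Ws(P)$, then $f$ is reducible.
\end{coro}

\begin{lemma}\label{l.foci}
If $\dim E_P>\dim E$, or if $\dim E=k$, then $f$ is reducible.
\end{lemma}

\begin{proof}
If $\dim E_P=2$ and $\dim E=1$, take any heteroclinic point $b$ and a rotation $\rho'$ with $S\rho'x(b)=0$. Then Lemma~\ref{l.flip} applies.

Now let $\dim E=k=2$, so that the leading multipliers of $Q$ are nonreal. If $\dim E_P=1$, the previous paragraph applies to $f^{-1}$.

It remains to treat $\dim E_P=\dim E=k=2$. Here $y\circ f=B_0y$ on $N$, where $B_0$ is a conformal expansion with irrational angle. Take a regular point $b$. After a local modification, $x(b)$ and $y(b)$ are nonzero and $SH_b$ is invertible and not conformal. As in Lemma~\ref{l.flip}, there is a compact arc of rotations $\rho$ for which $\rho SH_b$ has real eigenvalues of different moduli.

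Let $a=f^i(b)$, with $i$ large (a multiple of both periods in the periodic case). Put $\nu=y(a)$ and define $L=c\rho S$ by
\[
Lx(b)=y(b)-y(a)=y(b)-B_0^iy(b).
\]
As $i\to\infty$ we have $c\to\infty$, and $\rho$ lies in the above arc infinitely often. Fix such a large $i$. Then $y(b)$ is a repelling fixed point of $\phi_{b,0}$, and its derivative $K=LH_b$ has real eigenvalues of different moduli. Moreover, $\phi_{a,-i}(\nu)=y(b)$.

If $R(\nu)$ is the continuation of the fixed point, the derivative of $\nu\mapsto\phi_{a,-i}(\nu)-R(\nu)$ is
\[
I+KB_0^{-i}-(I-K)^{-1}.
\]
Its determinant is a rational function of $K$ that is nonzero at large multiples of $I$. So it is nonzero after a further modification of $H_b$. Proposition~\ref{p.realise} now gives a cycle between $P$ and a saddle of index $p+2$ whose two weakest unstable multipliers are real and have different moduli. After normalisation, this new cycle has $\dim E_P=2$ and $\dim E=1$, so the first paragraph applies to it.
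\end{proof}

Together with Lemma~\ref{l.normal}, this proves case (c) of Theorem~\ref{t.main}.

\section{Folds of the heteroclinic manifold}\label{s.folds}

A subset of $N$ is \emph{escaping} if it is path connected, $x$ and $w$ are bounded on it, and $|\xi|+|\eta|$ is unbounded on it.

\begin{prop}\label{p.escape}
Let $f$ be one of the normalised diffeomorphisms given by Lemma~\ref{l.normal}. Then $f$ is reducible or $N$ contains an escaping set.
\end{prop}

By Section~\ref{s.flip}, we may assume that $x$ and $w$ have no zeros on $N$ and that $\dim E_P\leqslant\dim E<k$. In particular, $S$ is injective. Since $N$ has a regular point, Sard's theorem gives a regular value in the image of the map $N\to\R^k/\im S$ induced by $y$. Let $\Gamma$ be a connected component of its preimage. It is a closed submanifold of $N$, without boundary, and $\dim\Gamma=\dim E_P$.

Since $\dim E<k$, the component $w$ consists of coordinates of $y$ outside $E$. So it is a nonzero constant on $\Gamma$. It follows that the iterates of $\Gamma$ are pairwise disjoint, and Section~\ref{ss.modif} applies to every compact part of $\Gamma$.

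Suppose that there is no escaping set. Then
\begin{equation}\label{e.proper}
\text{for every $C>0$, each component of $\{z\in\Gamma:|x(z)|<C\}$ is relatively compact.}
\end{equation}
In particular, $|x|$ has a local minimum at some point $e\in\Gamma$. We must show that $f$ is reducible.

We will take $\im L=\im S$ and choose $\nu$ in the affine space $\Pi$ that is parallel to $\im S$ and contains $y(\Gamma)$. The limit maps then take values in $\Pi$, and their eigenvalues normal to $\Pi$ vanish. Hence the hypotheses of Proposition~\ref{p.realise} can be checked inside $\Pi$. We only modify $y$ in the direction of $\im S$, so that $\Gamma$ is preserved. A point of $\Gamma$ is regular exactly when $y\colon\Gamma\to\Pi$ is a local diffeomorphism there.

\subsection{Real leading multiplier}
Here $\Gamma$ is a line or a circle. Identify $E_P$ with $\R$ so that $x>0$ on $\Gamma$, and use $S$ to identify $\Pi$ with $\R$. For even $j$, the limit maps become
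\[
y\longmapsto\nu+c\lambda^jx,\qquad \nu\in\R,\ c>0 .
\]
Put $t=\log x$ and $\ell=-2\log\lambda$. Primes denote derivatives along $\Gamma$. Two distinct points $a,b\in\Gamma$ are \emph{partners} if $t(a)\equiv t(b)$ modulo $\ell$, that is, if $\lambda^jx(a)=x(b)$ for some even $j$.

\begin{lemma}\label{l.partners}
The map $f$ is reducible if there are partners $a,b$ for which $\Delta y=y(b)-y(a)$ satisfies one of the following conditions:
\begin{itemize}
\item[(I)] $\Delta y\geqslant0$ and $\Delta y\,|t'(b)|\geqslant|y'(b)|$;
\item[(II)] $\Delta y>0$ and $\dfrac{\lambda^2}{1-\lambda^2}\,\Delta y\,|t'(a)|=|y'(a)|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda^jx(a)=x(b)$. In case (I), local modifications that keep $x(a)$ and $x(b)$ make both points regular and both inequalities strict. Put $\nu=y(a)$ and $c=\Delta y/x(b)$. Then $y(b)$ is a fixed point of $\phi_{b,0}$ with multiplier $\Delta y\,t'(b)/y'(b)$, so it is repelling. Also $\phi_{a,j}(\nu)=y(b)$. Adding a constant to $x$ near $a$ unfolds this coincidence transversely. Proposition~\ref{p.realise} gives a cycle between $P$ and a saddle of index $p+1$.

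In case (II), define $c>0$ and $\nu$ by
\[
y(b)=\nu+cx(b),\qquad y(a)=\nu+c\lambda^2x(b).
\]
Then $\phi_{b,0}$ fixes $y(b)$ and $\phi_{a,j+2}$ fixes $y(a)$. Moreover,
\begin{equation}\label{e.both}
\phi_{a,j}(y(a))=y(b),\qquad\phi_{b,2}(y(b))=y(a).
\end{equation}
If $a$ and $b$ are regular, the multipliers of the two fixed points are
\[
\kappa_a=\frac{\lambda^2\,\Delta y\;t'(a)}{(1-\lambda^2)\,y'(a)},\qquad
\kappa_b=\frac{\Delta y\;t'(b)}{(1-\lambda^2)\,y'(b)}.
\]
Modify the derivatives at $b$ so that $b$ is regular and $|\kappa_b|\ne1$. By the equality in (II), we can modify the derivatives at $a$ so that $a$ is regular and $|\kappa_a|$, $|\kappa_b|$ lie on opposite sides of $1$.

In \eqref{e.both}, the connection from the repelling point to the attracting one is transverse for fixed parameters. For the other connection, let $y_a(\nu)$ and $y_b(\nu)$ be the continuations of the fixed points. Each equation in \eqref{e.both} then reads $\lambda^{-2}(y_a-\nu)-(y_b-\nu)=0$. The derivative of the left side in $\nu$ is
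\[
\frac{\lambda^{-2}\kappa_a}{1-\kappa_a}-\frac{\kappa_b}{1-\kappa_b},
\]
which is nonzero after a slight change of $\kappa_a$. Proposition~\ref{p.realise} gives a cycle between saddles of indices $p$ and $p+1$.
\end{proof}

\begin{lemma}\label{l.exist}
Possibly after a local modification, there are partners satisfying \textup{(I)} or \textup{(II)}.
\end{lemma}

\begin{proof}
If $\Gamma$ is a circle, let $b$ be a maximum of $y$. Modify $x$ near $b$ so that $t'(b)\neq0$. Then $t$ takes the value $t(b)$ at another point $a$, and (I) holds because $y'(b)=0$.

Let $\Gamma$ be a line and assume that (I) never holds. By \eqref{e.proper}, $t$ is unbounded above on every half-line. Choose a compact arc $\Gamma_0$ such that $t(\Gamma_0)$ has length greater than $2\ell$. Every point of $\Gamma$ has a partner in $\Gamma_0$. Let $C=\max_{\Gamma_0}y$. If $y\leqslant C$ on $\Gamma$, then a maximum $b$ of $y$ and any partner of $b$ satisfy (I). So $y>C$ somewhere.

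At every point with $y>C$, the failure of (I) gives
\[
|y'|>(y-C)\,|t'| .
\]
Start at such a point and move in the direction of increasing $y$. The inequality shows that $y$ increases along a whole half-line $\Gamma_+$, and that $|dt/dy|$ is bounded there. Since $t$ is unbounded on $\Gamma_+$, we get $y\to+\infty$ along $\Gamma_+$.

Let $I_1$ be an arc from the local minimum $e$ to a point $a_1$ with $t'(a_1)\neq0$. Choose $b_0\in\Gamma_+$ with $y(b_0)$ very large. Then choose an integer $i$ with $t(b_0)<\min_{I_1}t+i\ell$. Finally, choose $b_1\in\Gamma_+$ beyond $b_0$ with $t(b_1)>\max_{I_1}t+i\ell$. Let $I_2$ be the arc from $b_0$ to $b_1$. On $I_1\times I_2$ consider
\[
F_1(a,b)=\frac{\lambda^2}{1-\lambda^2}\big(y(b)-y(a)\big)|t'(a)|-|y'(a)|,\qquad
F_2(a,b)=t(b)-t(a)-i\ell .
\]
We have $F_1\leqslant0$ for $a=e$, because $t'(e)=0$. We have $F_1>0$ for $a=a_1$, because $y(b)\geqslant y(b_0)$ is large. Also $F_2<0$ for $b=b_0$ and $F_2>0$ for $b=b_1$. The Poincar\'e--Miranda theorem gives a common zero, which is a pair satisfying (II).
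\end{proof}

These two lemmas prove Proposition~\ref{p.escape} when $\dim E_P=1$.

\subsection{Nonreal leading multipliers}
Now $\Gamma$ is a surface and $\im S=E$. The local minimum $e$ of $|x|$ is a critical point of $x|_\Gamma$. After local modifications, $e$ is regular and $x|_\Gamma$ has a nondegenerate fold at $e$.

\subsubsection{A second renormalisation}
Take affine coordinates $Y=(Y_1,Y_2)$ on $\Pi$, centred at $y(e)$, whose first axis is the kernel of the derivative of $x$. Choose $\rho$ so that $\rho S$ maps the image of this derivative to the first axis. For $L=c\rho S$, the limit map $\phi=\phi_{e,0}$ is
\[
\phi(Y)=\nu'+c\Big(\alpha Y_2+O(|Y|^2),\ \gamma Y_1^2+O\big(|Y_2||Y|+|Y|^3\big)\Big),\qquad\alpha\gamma\neq0,
\]
where $\nu'$ is a free parameter. Put
\[
\delta_1=-\frac1{\alpha\gamma c^2},\qquad\delta_2=\frac{\delta_1}{\alpha c},\qquad
Y=(\delta_1Z_1,\delta_2Z_2),\qquad\nu'=(0,\delta_2\tau).
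\]
In the coordinates $Z$, the family $\phi$ differs by $O(1/c)$, with all derivatives on compact sets, from
\[
T_\tau(Z_1,Z_2)=\big(Z_2,\mathsf q_\tau(Z_1)\big),\qquad \mathsf q_\tau(Z)=\tau-Z^2 .
\]
This limit family is known from homoclinic bifurcations \cite{Tat,GST}. Note that $T_\tau^2=\mathsf q_\tau\times\mathsf q_\tau$. We obtain a cycle from a strong homoclinic orbit of a neutral periodic point, an idea that goes back to \cite{BD}.

\subsubsection{A cycle for the limit map}
It is classical that the attracting orbit of period three of $\mathsf q_\tau$ undergoes a generic supercritical period doubling at $\tau_0=1.768\ldots$. Write $\mathsf q=\mathsf q_{\tau_0}$ and let $\omega$ be a point of this orbit. The positive fixed point $\vartheta=0.92\ldots$ of $\mathsf q$ is repelling.

The inverse branch $\psi(Z)=\sqrt{\tau_0-Z}$ is a decreasing map of $[0,\tau_0]$ into itself. It has no orbit of period two, because the two points of the $2$-cycle of $\mathsf q$ have product $1-\tau_0<0$. Since $0<\psi(-\vartheta)<\tau_0$, the points $\psi^i(-\vartheta)$, $i\geqslant1$, are positive and converge to $\vartheta$. Fix a large even $n$ and put $\vartheta_1=\psi^{3n-1}(-\vartheta)$. Then $\vartheta_1$ is close to $\vartheta$, and $\mathsf q^{3n}$ maps it to $\vartheta$ with nonzero derivative.

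The point $(\omega,\vartheta)$ is fixed by $T_{\tau_0}^6$. Its horizontal multiplier is $-1$ and its vertical multiplier is expanding. Let $R(\tau)$ be its continuation. The period doubling gives a smooth curve $(\tau(\epsilon),F_\epsilon)$, $|\epsilon|\leqslant\epsilon_0$, of fixed points of the twelfth iterate, with $F_0=R(\tau(0))$. For $\epsilon\ne0$, the point $F_\epsilon$ is a saddle and $R(\tau(\epsilon))$ is a source. The central arc between them is a transverse connection from the source to the saddle.

The local strong unstable manifold of $F_\epsilon$ is vertical. Take a short arc in it around the height $\vartheta_1$, and let $\Sigma_\epsilon$ be its image under the iterate of order $6n$. This is a vertical arc through $F_\epsilon$. Hence $\Sigma_{-\epsilon_0}$ and $\Sigma_{\epsilon_0}$ pass on opposite sides of the respective sources.

Fix $c$ large. The period doubling, the transverse connection, and the arcs $\Sigma_\epsilon$ persist for the family $\phi$. The arcs are nearly vertical and depend continuously on $\epsilon$. The two extreme ones still pass on opposite sides of the sources. So $\Sigma_{\epsilon_*}$ contains $R(\tau(\epsilon_*))$ for some $\epsilon_*$, which may be zero.

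The corresponding orbit has exactly one point whose second coordinate is near $-\vartheta$. A small neighbourhood of this point misses the rest of the orbit, the periodic orbits, and the iterates of the central arc. The map $\phi$ is a local diffeomorphism along the whole orbit. Choose $\epsilon\neq0$ arbitrarily close to $\epsilon_*$. Adding a small constant vector to $\phi$ near this point makes $\Sigma_\epsilon$ pass through the source, and varying the vector unfolds this connection transversely. Since $L\colon E_P\to E$ is invertible, these changes of $\phi$ are local modifications of $x$.

Proposition~\ref{p.realise} now gives a cycle between saddles of indices $p+1$ and $p+2$. This completes the proof of Proposition~\ref{p.escape}. \qed

\section{Proof of Theorem~\ref{t.main}: dissipative and thin saddles}\label{s.diss}

Assume that $f$ is not reducible, and let $g_n\to f$ be given by Lemma~\ref{l.normal}. For large $n$, the map $g_n$ is not reducible either. By Proposition~\ref{p.escape}, it has an escaping set $\Gamma_n$. We keep this notation in the next two sections.

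\subsection{Continua in the strong stable manifold}
Let $\Ws_\delta(P)$ be the closed local stable manifold of a small size $\delta$, independent of $n$.

\begin{lemma}\label{l.continuum}
Suppose that $\xi$ is unbounded on $\Gamma_n$ for infinitely many $n$. Along a subsequence, there are continua $K_n\subset\Wss(P,g_n)\cap\Ws_\delta(P,g_n)$ that converge to a nontrivial continuum $K$ with $P\in K\subset\mathcal K\cap\Ws_\delta(P,f)$. In particular, $P$ is not thin.
\end{lemma}

\begin{proof}
Fix such an $n$ and a point $z\in\Gamma_n$. For large $i$, the set $g_n^i(\Gamma_n)$ contains a path in $\Ws_\delta(P,g_n)$ from $g_n^i(z)$ to the boundary. On this path $|x|=O(\lambda^i)$. Let $K_n$ be a Hausdorff limit of these paths. It lies in $\{x=0\}$ and joins $P$ to the boundary. It also lies in the chain recurrence class of $P$ for $g_n$, because $N$ does.

A Hausdorff limit $K$ of the $K_n$ lies in $\mathcal K$, by upper semicontinuity of chain recurrence classes. If the leading multipliers of $P$ are simple for $f$, then the local strong stable manifold varies continuously, and $K\subset\Wss_\loc(P,f)$.
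\end{proof}

\subsection{A $C^\infty$ connecting lemma}

\begin{lemma}\label{l.connecting}
Let $g$ be normalised. Consider a sequence in $N$ along which $x$ and $w$ are bounded and $|\xi|+|\eta|\to\infty$. Assume that
\begin{itemize}
\item $P$ is dissipative or $\xi$ is bounded along the sequence, and
\item $Q$ is dissipative or $\eta$ is bounded along the sequence.
\end{itemize}
Then a $C^\infty$ perturbation of $g$, supported away from $\{P,Q\}\cup\Orb(X)$, makes $\Wu(Q)$ meet $\Wss(P)$ or makes $\Wuu(Q)$ meet $\Ws(P)$.
\end{lemma}

\begin{proof}
Rescale the charts so that $g$ is linear on the disjoint boxes $U_P=\{|\xi|,|u|\leqslant1\}$ and $U_Q=\{|\eta|,|s|\leqslant1\}$. Put $\sigma=\|A'\|$.

\smallskip
\noindent\emph{Choice of the saddle.} For a point $z$ of the sequence, let $h_P,h_Q\geqslant0$ be the least integers with $|A^{h_P}\xi(z)|\leqslant\frac12$ and $|B^{-h_Q}\eta(z)|\leqslant\frac12$. Let $t_P$ and $t_Q$ count the times $i\in[-h_Q,h_P)$ at which $g^i(z)$ lies in $U_P$ and in $U_Q$. Then
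\[
t_P+t_Q\leqslant h_P+h_Q\longrightarrow\infty .
\]
(In the periodic case, weight each term by the period of its saddle and allow a bounded error.) Pass to a subsequence along which each of $h_P,h_Q$ is bounded or tends to infinity. If $h_Q$ is bounded, then $t_P\leqslant h_P+O(1)$, and symmetrically. In any case, one of $t_P-h_P$ and $t_Q-h_Q$ is bounded above along a further subsequence. Reversing time if necessary, we may therefore assume
\begin{equation}\label{e.budget}
h_P\to\infty,\qquad t_P\leqslant h_P+O(1).
\end{equation}
Since $\xi$ is then unbounded, $P$ is dissipative: $\lambda\sigma<1$.

The points $z^+=g^{h_P}(z)$ lie in a fundamental domain of $\Ws_\loc(P)$ and satisfy $|x(z^+)|=O(\lambda^{h_P})$. We may assume that they converge to a point $(\xi_*,0)\in\Wss_\loc(P)\setminus\{P\}$. Fix a box
\[
V=\{|\xi-\xi_*|\leqslant\delta_0,\ |u|\leqslant\delta_0\}\subset U_P,\qquad\delta_0<\tfrac12 .
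\]
Take it so small that it misses $P$ and $\Orb(X)$, and that its $\xi$-ball is disjoint from all its images under $A^i$, $i\geqslant1$. Fix a bump function $\chi$ supported in $V$ and equal to one near $(\xi_*,0)$.

\smallskip
\noindent\emph{Earlier visits to $V$.} Let $u_1,\dots,u_m$ be the $u$-coordinates of the points at which the orbit visits $V$ before $z^+$. All these visits occur at times in $[-h_Q,h_P)$. After each of them the orbit must leave $U_P$ before it returns to $V$. Suppose that, from the $i$-th visit on, it has $d_i$ consecutive points in $U_P$. Then $\sigma^{d_i}|u_i|>1$. These stays are disjoint and precede $z^+$, so
\begin{equation}\label{e.product}
m\leqslant t_P,\qquad\prod_{i=1}^m|u_i|^{-1}\leqslant\sigma^{t_P}.
\end{equation}

\noindent\emph{The perturbation.} The polynomial
\[
\pi(u)=\prod_{i=1}^m\Big(1-\frac{\langle u,u_i\rangle}{|u_i|^2}\Big)
\]
equals one at $0$ and vanishes at each $u_i$. For $|u|\leqslant\delta_0$, the $i$-th factor and its gradient are both bounded by $|u_i|^{-1}$. By \eqref{e.product}, the derivatives of $\pi$ of order $l$ are bounded there by $(1+t_P)^l\sigma^{t_P}$. Define
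\[
h(\xi,u)=\big(\xi-\chi(\xi,u)\,\pi(u)\,x(z^+),\ u\big)
\]
on $V$, and extend $h$ by the identity. By \eqref{e.budget}, for every $l$,
\[
\|h-\mathrm{id}\|_{C^l}\leqslant C_l\,(1+h_P)^l\,(\lambda\sigma)^{h_P}\longrightarrow0 .
\]
The map $h$ fixes every point of the orbit before $z^+$. It sends $z^+$ to a point of $\Wss_\loc(P)$ whose forward orbit never returns to $V$. Hence $\Wu(Q)$ meets $\Wss(P)$ for $h\circ g$.
\end{proof}

\subsection{End of the proof in case (b)}
Take $n$ large. If $P$ is thin for $f$, then $\xi$ is bounded on $\Gamma_n$, by Lemma~\ref{l.continuum}. If $P$ is dissipative for $f$, it is also dissipative for $g_n$. The same holds for $Q$ and $\eta$. So Lemma~\ref{l.connecting} applies to $g_n$ and a sequence going to infinity in $\Gamma_n$. The perturbations it gives are normalised, and they are reducible by Corollary~\ref{c.flip}. Hence $g_n$ is reducible, a contradiction. \qed

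\section{Proof of Theorem~\ref{t.main}: hyperbolic limit sets}\label{s.limit}

Assume that the limit set $\Omega$ of $f$ is hyperbolic. By \cite{New72}, it is a finite disjoint union of basic sets, and every orbit converges to one basic set in the past and to one in the future. Let $\Lambda_P$ and $\Lambda_Q$ be the basic sets of the two saddles. Reversing time if necessary, we may assume that Lemma~\ref{l.continuum} applies. We will connect $\Wu(Q)$ to a point of $K_n$.

\begin{lemma}\label{l.chain}
Each basic set in $\mathcal K$ can be reached from $\Lambda_Q$ by a finite chain of heteroclinic orbits between basic sets.
\end{lemma}

\begin{proof}
Suppose that one cannot. Let $\chi$ be a continuous function equal to $1$ on the reachable basic sets and to $-1$ on the others. Take pseudo-orbits $(z_i)_{i\in\Z}$, with arbitrarily small jumps, that lie in $\Lambda_Q$ in the far past and in an unreachable basic set in the far future. Put the origin of time where the partial sums of $\chi$ are maximal. Then
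\[
\sum_{i=-m}^{-1}\chi(z_i)\geqslant0\geqslant\sum_{i=0}^{m-1}\chi(z_i)\qquad\text{for all }m\geqslant1 .
\]
A limit of these pseudo-orbits is a true orbit satisfying the same inequalities. It must go from a reachable basic set to an unreachable one, which is absurd.
\end{proof}

\begin{lemma}\label{l.segments}
There are a compact invariant set $O\supset\{P,Q\}\cup\Orb(X)$ and isolated points $z_0,\dots,z_m$ of $O$, with $z_m\in K$, that have the following properties. They lie on distinct nonperiodic orbits, different from $\Orb(X)$. For every $\epsilon>0$ there are
\begin{itemize}
\item a backward orbit in $\Wu(Q)$ that ends $\epsilon$-close to $z_0$, and
\item for $1\leqslant i\leqslant m$, an orbit segment that starts $\epsilon$-close to $z_{i-1}$ and ends $\epsilon$-close to $z_i$,
\end{itemize}
all of whose other points are $\epsilon$-close to $O\setminus\{z_0,\dots,z_m\}$.
\end{lemma}

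\begin{proof}
Suppose first that there is $z\in K\setminus\Omega$. By Lemma~\ref{l.chain}, there are distinct basic sets $\Lambda_Q=\Lambda_0,\dots,\Lambda_m$ with $z\in\Wu(\Lambda_m)$, and points $z_i\in\Wu(\Lambda_i)\cap\Ws(\Lambda_{i+1})$ for $i<m$. Put $z_m=z$. None of these points converges to $Q$, so none lies in $\Orb(X)$. Let $O$ be the union of $\Omega$ and the orbits of $X,z_0,\dots,z_m$. Transitivity of the $\Lambda_i$ and the shadowing lemma give the required orbits.

Now suppose that $K\subset\Omega$, so that $K\subset\Lambda_P$. We find $z\in K$ with $P\notin\alpha(z)$, following an argument of Ma\~n\'e \cite{Man}. Since $f^{-1}$ expands local stable manifolds, there are a small $\delta_1$ and an integer $n_1$ with the following property. If a continuum of diameter $\delta_1$ lies in a local stable manifold of $\Lambda_P$ and in $\Lambda_P$, then its image under $f^{-n_1}$ contains such a continuum of diameter $10\delta_1$. The latter has a subcontinuum of diameter $\delta_1$ at distance at least $\delta_1$ from the orbit of $P$. Starting in $K$ and repeating this step, we get $z\in K$ such that no point $f^{-in_1}(z)$, $i\geqslant1$, is within distance less than $\delta_1$ of that orbit. Thus $P\notin\alpha(z)$. As $z\in\Ws(P)$, we also have $z\notin\alpha(z)$.

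Take $z_1=z$ and any $z_0\in\Wu(Q)\cap\Ws(P)$. Choose $z'\in\Lambda_P\cap\Wu(P)$ in the stable manifold of a point of $\alpha(z)$. Let $O$ be the closure of the union of the orbits of $X,z_0,z',z$. Since $\omega(z')\subset\alpha(z)$, the points $z_0$ and $z_1$ are isolated in $O$. Follow the orbit of $z_0$ until it is very close to $P$. Then follow that of $z'$ until it is very close to $\alpha(z)$. Finally, follow the orbit of $z$ from its far past up to $z$. The two jumps are arbitrarily small and occur near $\Lambda_P$, so shadowing gives the required segment.
\end{proof}

Fix disjoint closed balls around $z_0,\dots,z_m$ that miss the rest of $O$. Take $\epsilon$ small and then $n$ large. The map $g_n$ has a backward orbit and segments as in Lemma~\ref{l.segments}, with $2\epsilon$ in place of $\epsilon$. Also, $K_n$ contains a point $\epsilon$-close to $z_m$. The subsequent iterates of this point avoid the balls, and so does the orbit of $g_n$ from $P$ to $Q$.

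Compose $g_n$ with translations of size $O(\epsilon)$, cut off in the fixed balls, that join the segments and send the last endpoint to this point of $K_n$. The new map is normalised, and $\Wu(Q)$ meets $\Wss(P)$. By Corollary~\ref{c.flip} it is reducible. Letting $\epsilon\to0$ and $n\to\infty$, we find that $f$ is reducible, a contradiction. This proves case (a) and completes the proof of Theorem~\ref{t.main}. \qed

\section{Proof of Theorem~\ref{t.generic}}\label{s.generic}

It suffices to show that every nonreducible $f\in\mathcal C^r$ is $C^1$ accumulated by relatively $C^1$ open subsets of $\mathcal C^r$ that consist of reducible maps.

Let $g=g_n$ be as in Section~\ref{s.diss}. Up to reversing time, $\xi$ is unbounded on its escaping set. Iterating points of this set into a fundamental domain of $\Ws(P)$, we see that $\Wu(Q)$ accumulates on a point $z_*\in\Wss(P)\setminus\{P\}$.

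We apply Hayashi's connecting lemma \cite{Hay,WX} at $z_*$. It joins a forward orbit and a backward orbit that pass close enough to a nonperiodic point. The perturbation is $C^1$ small and is supported in an arbitrarily thin neighbourhood of a fixed finite piece of the orbit of that point. We take this neighbourhood disjoint from $\{P,Q\}\cup\Orb(X)$ and from the rest of the forward orbit of $z_*$. The cycle is then preserved, and $\Wu(Q)$ meets $\Wss(P)$.

The dimensions of these two manifolds add up to $d+k-\dim E_P\geqslant d$, so we can make the intersection transverse. We then smooth the map and restore the connection at $X$. Every $C^1$ close element of $\mathcal C^r$ has such a transverse intersection, and so do its normalised approximations. It is therefore reducible, by Corollary~\ref{c.flip}. \qed

\begin{remark}\label{r.left}
The proof shows what a negative answer to the question in the introduction would require. Up to reversing time, there would be normalised maps for which $\Wu(Q)$ accumulates exponentially fast on $\Wss(P)\setminus\{P\}$, while no $C^r$ small perturbation supported away from $\{P,Q\}\cup\Orb(X)$ connects these manifolds. We do not know whether this can happen.
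\end{remark}

\section{Proof of Theorem~\ref{t.local}}\label{s.local}

\subsection{The example}
Choose nonresonant multipliers
\[
\lambda_0>1>\lambda_1>\lambda_2>\lambda_3>0,\qquad
\beta_0>\beta_1>\beta_2>1>\beta_3>0,\qquad\lambda_0\lambda_1<1<\beta_2\beta_3 .
\]
In charts $(z_0,z_1,z_2,z_3)$ at two fixed points $P$ and $Q$, let $f$ be $\mathsf A=\operatorname{diag}(\lambda_i)$ and $\mathsf B=\operatorname{diag}(\beta_i)$. Let the transition from $P$ to $Q$ be the translation that takes $(1,0,0,0)$ to $(0,0,0,1)$. Let the transition from $Q$ to $P$ be the identity in coordinates near $(0,1,1,0)$. For suitable boxes around the saddles, these are orientation preserving embeddings of four disjoint balls with disjoint images. So they extend to a diffeomorphism of any closed $4$-manifold. The two transitions define a contour.

Fix a small $\delta>0$. Below, the constants in $O(\cdot)$ depend only on the multipliers of $f$. For $r_0$ large, every $g$ that is $C^{r_0}$ close to $f$ has $C^1$ linearising charts close to those of $f$, by Sternberg's theorem with continuous dependence (see \cite{Ste} and its use in \cite{PV}). We keep the names $\lambda_i,\beta_i$ for the multipliers of $g$.

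An orbit contained in a small neighbourhood $U$ of the contour is made of \emph{passages}. A passage of type $(n,m)$ consists of $n$ iterates near $P$, the transition to $Q$, and $m$ iterates near $Q$. We allow $n=\infty$ for orbits coming from $P$, and $m=\infty$ for orbits converging to $Q$. Choose $U$ and $\mathcal U$ so small that, for all $g\in\mathcal U$:
\begin{itemize}
\item the derivatives of both transitions are $I+O(\delta)$;
\item the finite ends of each passage are $\delta$-close to $(0,1,1,0)$;
\item in each of $\mathsf A^n$ and $\mathsf B^m$, every diagonal entry is at most $\delta$ times the previous one.
\end{itemize}

\subsection{One sojourn time is frozen}
Let $z\mapsto z'$ be the transition in a passage of type $(n,m)$. Then
\[
z_i=\lambda_i^n(1+O(\delta)),\quad z_i'=\beta_i^{-m}(1+O(\delta))\quad(i=1,2),\qquad
z_3=O(\lambda_3^n),\quad z_0'=O(\beta_0^{-m}).
\]
The transition can be written as
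\begin{equation}\label{e.cross}
(z_1',z_2')=\mu+(z_1,z_2)+\varrho(z_0',z_1,z_2,z_3),
\end{equation}
where $\mu=\mu(g)\in\R^2$, $\varrho(0)=0$, and $\varrho$ is $O(\delta)$-Lipschitz. Hence
\[
\mu=(-\lambda_1^n,\ \beta_2^{-m})+O(\delta)\max(\lambda_1^n,\beta_2^{-m}).
\]
If $\mu=0$, the only possible type is $(\infty,\infty)$, and the only periodic orbits in $U$ are $P$ and $Q$. If $\mu\neq0$ and $|\mu_2|\geqslant|\mu_1|$, then $\beta_2^{-m}=\mu_2(1+O(\delta))$. So all passages have the same finite $m$. If $|\mu_1|>|\mu_2|$, all have the same finite $n$. Reversing time exchanges these two cases, so we assume that $m$ is frozen.

Suppose that two types $(n,m)$ and $(n',m)$ occur, with $n<n'\leqslant\infty$. Subtracting the first components of \eqref{e.cross} gives $\lambda_1^n=O(\delta)\beta_1^{-m}$. We conclude that
\begin{equation}\label{e.alternative}
\text{at most one type occurs, or $\beta_1^m\lambda_1^n=O(\delta)$ for all passages.}
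\end{equation}

\subsection{Periodic orbits}
The derivative along a periodic orbit with $l$ passages is a product of $l$ matrices of the form
\begin{equation}\label{e.matrices}
(I+O(\delta))\,\mathsf B^m\,(I+O(\delta))\,\mathsf A^n .
\end{equation}
In each exterior power, these matrices preserve a cone of width $O(\delta)$ around the dominant coordinate axis. The same holds for their inverses. It follows that the product has four simple positive eigenvalues. The $i$-th is a product of $l$ factors $\beta_i^m\lambda_i^n(1+O(\delta))$. Its eigenvector stays $O(\delta)$-close to the $i$-th axis under the successive factors, and its $i$-th coordinate keeps its sign.

Consider the second case of \eqref{e.alternative}. All periodic orbits in $U$ other than $Q$ have index one. By shadowing, so do all transitive hyperbolic sets in $U$ other than $\{Q\}$. Since $m$ is finite, no other orbit in $U$ converges to $Q$. Hence $U$ contains no heterodimensional cycle.

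Consider the first case of \eqref{e.alternative}. Let $(\zeta_j)$ be the starting points of the successive passages of a periodic orbit. By the mean value theorem, the differences $\zeta_{j+1}-\zeta_j$ are mapped one to the next by matrices of the form \eqref{e.matrices}. If they were nonzero, they would be eigenvectors of the cyclic products. One of their coordinates would then have constant sign. This is impossible, because their sum over a period is zero. So every periodic orbit in $U$ other than $P$ and $Q$ has just one passage.

In this case, and also when $\mu=0$, the periods in $U$ are bounded. By shadowing, every transitive hyperbolic set in $U$ is then a periodic orbit. A Kupka--Smale diffeomorphism has no heterodimensional cycle between periodic orbits. This proves Theorem~\ref{t.local}. \qed

\end{document}
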